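# The homoclinic orbit and the range of chaos in the Lorenz equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that whenever $3s>2q+1$, the principal homoclinic orbit of the Lorenz equations occurs at exactly one value $R^*$ of the Rayleigh number, and that the equations have a topological horseshoe for every $R$ slightly larger than $R^*$. When $3s\le 2q+1$, every solution converges to an equilibrium. Thus the equations are chaotic for some $R$ if and only if $3s>2q+1$. No computer assistance is used.

## 1. Introduction

Numerical experiments indicate that chaos first appears in the Lorenz equations [13] when the unstable manifold of the origin forms a homoclinic loop. Hastings and Troy [8, 9] proved by shooting that such a loop exists for $(s,q)$ near $(10,1)$ and some $R\in(1,1000)$. They also showed that two unverified hypotheses, their Conditions A and B, imply the existence of solutions realizing every sequence of 1's and 3's.

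The existence of the loop is now understood. After earlier work of Belykh [2] and others, Chen [3] proved that a homoclinic orbit exists for some $R$ if and only if $3s>2q+1$; see also Leonov [12]. These arguments do not show that the value of $R$ is unique, or that the loop produces chaos.

Chaos has been proved with computer assistance at particular parameter values [5, 6, 14, 19], most recently at $(s,q,R)=(10,8/3,18)$ in [15]. Analytic results are known at special parameters, in work of Chen [4] and of Pinsky [18]. The Lorenz attractor found analytically by Ovsyannikov and Turaev [16] occurs in an extended model, at parameters which do not correspond to the Lorenz equations.

We treat all $s,q>0$. Theorem 1 shows that the principal loop occurs at exactly one value of $R$. Theorem 2 shows that chaos appears immediately above this value, with no further hypothesis. Theorem 3 excludes chaos for all other $(s,q)$.

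For $R>1$, let $\gamma^+$ be the branch of the unstable manifold of the origin on which $x>0$ for large negative $t$.

**Theorem 1.** *Suppose that $3s>2q+1$, and consider the system*
$$x'=s(y-x),\qquad y'=Rx-y-xz,\qquad z'=xy-qz. \tag{1}$$
*There is a number $R^*$, with*
$$R_0:=\frac{(q+1)(q+s)}{s}<R^*<R_1:=\frac{(2s-q)^2}{s}\Big(2+\frac{3q}{3s-2q-1}\Big)^2,$$
*such that the following hold on $\gamma^+$.*

*(a) If $1<R<R^*$, then $x>0$ for all $t$, and no orbit is homoclinic to the origin.*

*(b) If $R=R^*$, then $\gamma^+$ is homoclinic, $x>0$, and $x'$ changes sign exactly once.*

*(c) If $R>R^*$, then $x$ has a first zero, and $x'$ changes sign exactly once before it.*

For $(s,q)=(10,8/3)$, $R^*$ is the value near $13.927$ located by Hassard and Zhang [7]. As far as we know, its uniqueness had not been proved for any $(s,q)$. Theorems 2 and 3 together give the following.

**Corollary.** *For $s,q>0$ the following are equivalent:*

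*(i) $3s>2q+1$;*

*(ii) for some $R>0$, (1) has a solution which does not converge to an equilibrium;*

*(iii) for an interval of values of $R$, (1) has positive topological entropy and infinitely many periodic orbits.*

We do not prove that all solutions converge when $R<R^*$, and our interval of chaos is not explicit. These questions are discussed at the end.

## 2. Proof that the homoclinic value is unique

Solutions of (1) are bounded for $t\ge0$. The $z$-axis is invariant, so off this axis the zeros of $x$ are simple. Put
$$\lambda=s+1,\quad \beta=2s-q,\quad \rho=s(R-1),\quad \kappa=\beta-\tfrac{\lambda}{2}=\tfrac12(3s-2q-1).$$
With $X=x^2/2$ and $u=sz-X$, the system takes the well-known form (see [16])
$$x''+\lambda x'=(\rho-X-u)x,\qquad u'=\beta X-qu. \tag{2}$$
Let $D(w)=\rho-\lambda w-w^2$, with roots $w_-<0<w_+$. The eigenvalues at the origin are $w_\pm$ and $-q$. Where $x\ne0$, define
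$$w=x'/x,\qquad h=-w',\qquad B=h-X/2,\qquad r=u/X,\qquad \xi=X+u .$$
Then $X'=2wX$, $h=\xi-D(w)$, and $B=X/2+u-D(w)$. Differentiation gives
$$r'=\beta-(2w+q)r,\qquad \xi'=(2w+2s)X-q\xi, \tag{3}$$
$$(e^{\lambda t}XB)'=e^{\lambda t}X^2(\kappa-qr), \tag{4}$$
$$B'=(2\kappa+q)h-\Theta,\qquad\text{where}\quad \Theta=(2w+4s)B+qD(w). \tag{5}$$

In this section and the next, $\kappa>0$, so that $0<\lambda<2\beta<4s$. On $\gamma^+$ we have $u>0$, and we put $\sigma=w_+-w$. As $t\to-\infty$,
$$w\to w_+,\qquad r\to r_0:=\beta/(2w_++q).$$
Since $h'=\xi'-(2w+\lambda)h$, $h$ is asymptotic to a positive multiple of $X$, and so $h/\sigma\to2w_+$. From
$$r''=2hr-(2w+q)r',\qquad u''=2\beta wX-qu'$$
we see that $r'>0$ as long as $h>0$, and that $u'>0$ as long as $w\ge0$.

If $qr_0\ge\kappa$, then (4) shows that $B<0$ near $-\infty$. Otherwise $B>0$ near $-\infty$. In that case, at a first zero of $B$ we have $qr\ge\kappa$ and $r'>0$, so $B$ changes sign there. Hence $\gamma^+$ is of exactly one of three types.

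- *Type I:* $B$ takes a negative value before $x$ has a zero.
- *Type II:* $x>0$ and $B>0$ for all $t$.
- *Type III:* $x$ has a first zero, and $B>0$ before it.

**Lemma 1.** *In type I, $x>0$ for all $t$ and $\gamma^+$ is not homoclinic. In type II, $\gamma^+$ is homoclinic, $w$ decreases from $w_+$ to $w_-$, and $\Theta>0$.*

**Lemma 2.** *The branch $\gamma^+$ is of type I for $R=R_0$, and of type III for $R\ge R_1$.*

**Lemma 3.** *The branch $\gamma^+$ is of type II for at most one $R$.*

Theorem 1 follows by shooting in $R$, as in [8]. Type I is an open condition on $R$. So is type III, since by Lemma 1 it holds exactly when $x$ has a zero. By Lemmas 2 and 3, type II occurs at exactly one $R^*$, which lies in $(R_0,R_1)$. By connectedness, the type is I on $(1,R^*)$ and III on $(R^*,\infty)$. In types II and III, $w$ is strictly decreasing while $x>0$, which gives the statements about $x'$. The other branch $\gamma^-$ is the mirror image of $\gamma^+$, so (a) follows as well.

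*Proof of Lemma 1.* Suppose that $\gamma^+$ is not of type III and that $B>0$ on a maximal interval $J=(-\infty,t_B)$, with $t_B\le\infty$. On $J$ we have $w>w_-$. Indeed, otherwise $w'=D(w)-\xi$ would force $w\to-\infty$ in finite time with $B>0$, which is type III. So $D(w)>0$ on $J$.

If $t_B=\infty$, then $w$ decreases to a limit and $\int X\le2\int h<\infty$. Hence $X$, $u$, $h$ and $B$ tend to $0$, and $w\to w_-$. The orbit is homoclinic.

In either case $\Theta>0$ near $-\infty$. At a zero of $\Theta$ in $J$ we must have $2w+4s<0$, and then (5) gives
$$\Theta'=h\,[(2w+4s)(2\kappa+q)+q(2w+\lambda)-2B]<0 .$$
After such a zero, $\Theta$ would stay negative and $B$ would increase, contradicting $B\to0$ as $t\to t_B$. Thus $\Theta>0$ on $J$. If $t_B$ is finite, then also $\Theta(t_B)=q(X/2+u)>0$.

It remains to treat type I. Let $w_B,r_B$ be the values of $w,r$ at $t_B$; if $qr_0\ge\kappa$, take $w_B=w_+$ and $r_B=r_0$. Then $qr_B\ge\kappa$. For $w_B\le w<w_+$, let $\hat B(w),\hat r(w),\hat h(w)$ be the values of $B,r,h$ on the initial arc $t\le t_B$. For $w\le w_B$, let $\hat B=0$ and $\hat r=r_B$. Just after $t_B$ (or near $-\infty$, if $qr_0\ge\kappa$), the orbit lies in the region
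$$x>0,\qquad w<w_+,\qquad B<\hat B(w),\qquad r>\hat r(w).$$
We claim that it stays there.

It cannot reach $w=w_+$, where $w'=-\xi<0$. It cannot reach $x=0$, because $B<0$ implies $w>w_-$. Consider then a first time at which $B=\hat B$ or $r=\hat r$.

If $w\ge w_B$ at this time, the two equalities cannot both hold, since the orbit would then meet its own initial arc. As $X=(D+B)/(\frac12+r)$ and $h=X/2+B$, it follows that $h<\hat h$. By (3) and (5), according to which equality holds,
$$(r-\hat r(w))'=r'\,(1-h/\hat h)>0\qquad\text{or}\qquad (B-\hat B(w))'=\Theta\,(h/\hat h-1)<0 .$$
If $w\le w_B$, then $r=r_B$ implies $r'>0$, while $B=0$ and $r>r_B$ imply $B'=X(\kappa-qr)<0$. At $w=w_B$ both computations apply. In each case the sign is wrong for a first exit, and the claim follows.

Finally, suppose that this orbit tends to the origin. Since $w'=D(w)-\xi$ and $x\to0$, we have $w\to w_-$. By (4), $-e^{\lambda t}XB$ is eventually positive and increasing. But $B$ is bounded and $X$ decays at the rate $2|w_-|>\lambda$, a contradiction. ∎

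*Proof of Lemma 2.* First let $R\ge R_1$. Then
$$\Delta:=w_+-w_-\ge2\sqrt{sR}\ge4\beta+3q\beta/\kappa .$$
In particular $qr_0<\kappa$, so $B>0$ near $-\infty$. As long as $B>0$, we have $u'<2\beta h=2\beta\sigma'$, and so $u<2\beta\sigma$. Let $Z=B-\frac23\kappa\sigma$. Using (4), $X=2(D+B-u)$ and $D=\sigma(\Delta-\sigma)$, we find
$$Z'=(\tfrac23\kappa-2w-\lambda)Z+\tfrac23\kappa(\Delta+\tfrac23\kappa)\sigma-(\tfrac43\kappa+q)u>(\tfrac23\kappa-2w-\lambda)Z .$$
Near $-\infty$ the coefficient of $Z$ is negative and $Z\to0$, so $Z>0$ there. Therefore $B>\frac23\kappa\sigma$ for as long as $x>0$. This excludes types I and II.

Now let $R=R_0$, which means that $w_+=q$. Rescale time by $q$, and $X,u$ by $q^2$. Then (2) keeps its form, with $q=w_+=1$ and $\lambda>s=(1+\beta)/2$. If $\kappa\le r_0=\beta/3$, the type is I. Otherwise $\beta>3\lambda/4$, so $\beta>3/5$ and $\lambda>4/5$.

Suppose that the type is II or III. Then $\sigma$ increases through all of $(0,5/2]$, since $\Delta=2+\lambda>5/2$. Put
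$$n=\beta/r,\qquad k=h/\sigma,\qquad \eta=3-\tfrac65\sigma,\qquad P=n-\eta,\qquad Q=k-\tfrac23\eta .$$
Both $P$ and $Q$ tend to $0$ as $t\to-\infty$. We have $\xi=\sigma E$ with $E=2+\lambda-\sigma+k$, and (3) gives
$$P'=-(n+\tfrac45\sigma)P+\tfrac65\sigma Q,\qquad Q'=\tfrac95\sigma k+(L-k)E, \tag{6}$$
where
$$L=\frac{\xi'}{\xi}=(3+\beta-2\sigma)\frac{n}{n+\beta}-1 .$$

Suppose that $Q=0$, $P\le0$ and $0<\sigma\le5/2$. Then $E>(\beta+3\eta)/2$. If $2\sigma\le3+\beta$, then $L-k\le-\frac25\sigma(\beta+3\eta)/(\beta+\eta)$, and so
$$Q'<-\frac{\sigma}{5}\,\frac{\beta^2+3\eta^2}{\beta+\eta}<0 . \tag{7}$$
If $2\sigma>3+\beta$, then $L<-1$, and
$$6Q'<-\big(12\eta^2+(2\beta-9)\eta+3\beta\big)\le-\big(12\eta^2-\tfrac{39}{5}\eta+\tfrac95\big)<0 .$$

Near $-\infty$, the first equation in (6) gives $P=o(\sigma)$. The second equation and (7) then give $Q'\le-(4+\lambda+o(1))Q-c\sigma$ for some $c>0$. So $Q<0$ near $-\infty$. By (6), $P<0$ as long as $Q<0$, and by the preceding paragraph $Q$ has no first zero with $\sigma\le5/2$. At $\sigma=5/2$ we obtain $n<\eta=0$, which is absurd. ∎

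To prove Lemma 3 we show that a loop at a larger $R$ would be a narrower pulse, and that (4) forbids this. We need an inequality for log-concave functions.

Fix a real number $c$. Call a positive $C^2$ function $Y$ *admissible* if $Y(0)=\max Y=1$, if $m=Y'/Y$ satisfies $m'<0$, and if the limits $m(\pm\infty)$ are finite with $|m(\pm\infty)|>-c$. Define
$$\Lambda(Y)=\iint_{\tau<t}e^{-c(t-\tau)}Y(t)Y(\tau)\,d\tau\,dt\ \Big/\int Y^2 .$$

**Lemma 4.** *Let $Y_1,Y_2$ be admissible. Suppose that $|m_2(t_2)|>|m_1(t_1)|$ whenever $t_1t_2>0$ and $Y_1(t_1)=Y_2(t_2)$. Then $\Lambda(Y_2)<\Lambda(Y_1)$.*

*Proof.* For an admissible $Y$, let
$$a(t)=\int_0^\infty e^{-c\tau}\frac{Y(t-\tau)}{Y(t)}\,d\tau,\qquad b(t)=\int_0^\infty e^{-c\tau}\frac{Y(t+\tau)}{Y(t)}\,d\tau,\qquad \Gamma=a+b-cab .$$
We first show that
$$\Gamma(t)>\Lambda(Y)\quad\text{for all }t. \tag{8}$$
This uses only that $m$ is continuous and strictly decreasing, with limits as above.

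By log-concavity, $a$ is strictly increasing and $b$ is strictly decreasing. Also
$$1-ca=a'+ma,\qquad 1-cb=-b'-mb .$$
Hence $\Gamma'=m(ab'-a'b)$, and $\Gamma$ is least at $t=0$. Write $a_0,b_0,\Gamma_0$ for the values there. For $t>0$,
$$\Gamma_0-b=a_0(1-cb)+(b_0-b)(1-ca_0)\ge a_0(1-cb),$$
because $1-ca_0=a'(0)\ge0$. Integration by parts gives
$$\int_0^\infty Y^2(1-cb)=b_0+\int_0^\infty mY^2b>b_0+b_0\int_0^\infty mY^2=\frac{b_0}{2}.$$
Thus $\int_0^\infty Y^2(\Gamma_0-b)>a_0b_0/2$, and in the same way $\int_{-\infty}^0Y^2(\Gamma_0-a)>a_0b_0/2$. The numerator of $\Lambda(Y)$ equals
$$a_0b_0+\int_{-\infty}^0Y^2a+\int_0^\infty Y^2b .$$
It is therefore less than $\Gamma_0\int Y^2$, which proves (8).

Now let $\varphi$ be the increasing function with $Y_1(\varphi(t))=Y_2(t)$. Then $j=\varphi'-1$ is bounded, and positive for $t\ne0$. For $0\le\theta\le1$, put $\varphi_\theta(t)=t+\theta(\varphi(t)-t)$ and define $Y_{(\theta)}$ by $Y_{(\theta)}\circ\varphi_\theta=Y_2$. Its logarithmic derivative satisfies $1/m=(1-\theta)/m_2+\theta/m_1$ at corresponding points, so (8) applies to it.

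Change variables by $\varphi_\theta$ in both integrals defining $\Lambda(Y_{(\theta)})$, and differentiate in $\theta$. The conditions on $m_1(\pm\infty)$ supply an integrable majorant. The derivative of the denominator is $\int jY_2^2$. In the numerator, the two Jacobians contribute the terms $a$ and $b$ of $\Gamma$, and the exponential contributes $-cab$. Hence
$$\frac{d}{d\theta}\Lambda(Y_{(\theta)})=\int jY_2^2\,\big[\Gamma_{(\theta)}\circ\varphi_\theta-\Lambda(Y_{(\theta)})\big]\ \Big/\int Y_{(\theta)}^2>0 .$$
Since $Y_{(0)}=Y_2$ and $Y_{(1)}=Y_1$, the lemma follows. ∎

*Proof of Lemma 3.* Suppose that type II occurs at $\rho_1<\rho_2$. Use $w$ as the independent variable on both orbits. Its range $I$ on the first orbit has closure inside its range on the second. For any quantity $f$, write $\delta f=f_2-f_1$ at equal $w$, and $\dot f=-df/dw=f'/h$. Put $\Phi=(2w+2s)\delta X-q\,\delta\rho$. From (3), (5) and $\delta\xi=\delta h+\delta\rho$,
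$$\begin{aligned}
h_2(\delta r)^{\cdot}&=-(2w+q)\,\delta r-(r_1'/h_1)\,\delta h,\\
h_2(\delta B)^{\cdot}&=-(2w+4s)\,\delta B+(\Theta_1/h_1)\,\delta h-q\,\delta\rho,\\
h_2(\delta h)^{\cdot}&=\Phi-(q+\xi_1'/h_1)\,\delta h .
\end{aligned} \tag{9}$$
We shall also use that
$$\dot\Phi=-2\,\delta X+2w(2w+2s)\,\delta(X/h)<0\quad\text{if}\quad -s<w<0,\ \ \delta h\le0,\ \ \delta X>0. \tag{10}$$

We claim that $\delta h>0$ on $I$. This holds near both ends, where $h_1\to0$. Suppose that $\delta h$ has a largest zero $w_a$. Then $\Phi(w_a)\le0$.

At the upper end of $I$, $r_1\to\beta/(2w+q)$, which exceeds $r_2$ because $r_2'>0$. The first equation in (9) then gives $\delta r(w_a)<0$. Since $\delta\xi(w_a)=\delta\rho>0$ and $X=\xi/(1+r)$, we get $\delta X>0$ and $\delta B=-\delta X/2<0$ at $w_a$.

If $w_a\ge0$, then $\xi_1'>0$ there. The formula $\xi'=\xi[(2w+2s)/(1+r)-q]$ would then give $\Phi=\delta(\xi')>0$. So $w_a<0$.

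If $\Phi(w_a)=0$, then $w_a>-s$, and by (10) $\Phi>0$ just above $w_a$. This makes $\delta h<0$ just above $w_a$, which is false. So $\Phi(w_a)<0$. It follows that $\delta h<0$ on an interval $(w_b,w_a)$, with $\delta h(w_b)=0$ and $\Phi(w_b)\ge0$.

Since $\Theta_1>0$, the second equation in (9) shows that $\delta B<0$ on $[w_b,w_a]$. Hence $\delta X(w_b)>0$, and $\Phi(w_b)\ge0$ forces $w_b>-s$. On this interval
$$(\ln(X_2/X_1))^{\cdot}=2w(1/h_2-1/h_1)\le0,$$
so $\delta X>0$ throughout it. Now (10) gives $\Phi(w_b)<\Phi(w_a)<0$. This contradiction proves the claim.

On each orbit let $Y$ be $e^{\lambda t/2}X$, translated and normalized so that its maximum is $Y(0)=1$. Then $m=2w+\lambda/2$, and $Y$ is admissible for $c=q-\lambda/2$. As a function of $w$,
$$-\ln Y=\int_{-\lambda/4}^{w}\frac{2v+\lambda/2}{h(v)}\,dv .$$
Since $h_2>h_1$, the second orbit reaches each level of $Y$ at a larger $|m|$ than the first. By Lemma 4, $\Lambda(Y_2)<\Lambda(Y_1)$.

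On the other hand, $e^{\lambda t}XB\to0$ at $\pm\infty$ on each orbit. Integrating (4) and using $u(t)=\beta\int_{-\infty}^te^{-q(t-\tau)}X(\tau)\,d\tau$, we find
$$\Lambda(Y_1)=\frac{\kappa}{q\beta}=\Lambda(Y_2).$$
This is a contradiction. ∎

## 3. The existence of complicated solutions

It has long been known that a symmetric pair of loops creates a horseshoe, provided that its saddle value is positive and its separatrix value is nonzero [1, 10]. The difficulty is to verify these two conditions for (1). The first is the inequality $w_+>q$, which holds at $R^*$ because $R^*>R_0$. The second is the content of the next lemma. We then construct the horseshoe directly.

Let $R=R^*$. In the coordinates $(x,x',u)$, the adjoint variational equation along $\gamma^+$ is
$$\psi_0'=(3X+u-\rho)\psi-\beta x\chi,\qquad \psi'=\lambda\psi-\psi_0,\qquad \chi'=x\psi+q\chi .$$
Up to a factor, it has one solution $\Psi=(\psi_0,\psi,\chi)$ which decays at $+\infty$. This solution is normal to the stable manifold. In particular it is orthogonal to the vector field, so it also decays exponentially at $-\infty$. Its direction tends to $\pm(-w_-,1,0)$ at $+\infty$, and we choose the plus sign.

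**Lemma 5.** *There is a constant $C_0$ such that $\chi>0$ and $|\psi|\le C_0\chi$ for all large negative $t$.*

*Proof.* Let $\mu=x\psi$ and $V=x\psi_0+x'\psi$. Then
$$\chi'=q\chi+\mu,\qquad \mu'=(2w+\lambda)\mu-V,\qquad V'=2X(\mu-\beta\chi),\qquad h\mu=wV+u'\chi .$$
The last relation is the orthogonality to the vector field. Put $T=\chi-V/X$. Since $X$ is monotone near $\pm\infty$, the equation for $V$ shows that $T\to0$ at both ends. Using $\Theta=(2w+2\beta+q)h-wX-u'$, we obtain
$$hT'=\Theta\chi-2wBT,\qquad h\chi'=(qh+wX+u')\chi-wXT . \tag{11}$$

The integrating factor $\exp\int 2wB/h$ of the first equation is bounded, because $w$ changes from positive to negative and $B>0$. Recall that $\Theta>0$. Since $T\to0$ at both ends, $\chi$ cannot be negative everywhere. It is negative for large $t$, since there $\mu>0$ and $\chi\to0$. So $\chi$ has a last zero $t_1$, and the first equation in (11) gives $T>0$ on $[t_1,\infty)$.

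If $w(t_1)\le0$, the second equation in (11) would make $\chi$ positive after $t_1$. Hence $w(t_1)>0$, and $\mu(t_1)=-wXT/h<0$.

Go backwards from $t_1$. As long as $\mu<0$, we have $\chi>0$. At a first zero of $\mu$ we would have $\mu'\le0$, whereas in fact $\mu'=-V=u'\chi/w>0$ there. Thus $\mu<0<\chi$ for all $t<t_1$.

The positive function $\omega=-\psi/\chi$ satisfies
$$\omega'=\omega\,(x\omega+w+\lambda-q-h/w)-u'/(wx).$$
As $t\to-\infty$, $w+\lambda-q-h/w\to w_++\lambda-q>0$ and $u'/(wx)\to0$. So for large negative $t$, $\omega'>0$ whenever $\omega\ge1$. Hence $\omega$ is bounded as $t\to-\infty$. ∎

**Theorem 2.** *Suppose that $3s>2q+1$. There is an $R^{**}>R^*$ such that the following hold for every $R\in(R^*,R^{**})$.*

*(a) A Poincaré map of (1), restricted to a compact invariant set, is semiconjugate to the full shift on two symbols. Every periodic sequence is realized by a periodic orbit, and the flow has positive topological entropy.*

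*(b) Let $\{M_j\}_{j\in\mathbb Z}$ be any sequence of odd positive integers. There is a bounded solution for which the zeros of $x$ form an increasing sequence $\{t_j\}_{j\in\mathbb Z}$, and $x'$ changes sign exactly $M_j$ times in $(t_j,t_{j+1})$. If $\{M_j\}$ is periodic, the solution can be chosen periodic.*

*Proof.* Throughout, $R$ is near $R^*$. We first study the passage near the origin. For a solution $(\delta x,\delta x',\delta u)$ of the variational equation, form the minors (compare [16])
$$m_1=x'\delta x'-x''\delta x,\qquad m_2=x'\delta u-u'\delta x,\qquad m_3=x''\delta u-u'\delta x' .$$
They do not change if a multiple of the vector field is added to the variation, and they satisfy
$$m_1'=-\lambda m_1-xm_2,\qquad m_2'=m_3-qm_2,\qquad m_3'=(\rho-u-3X)m_2-(\lambda+q)m_3-\beta xm_1 .$$
At the origin this linear system has two negative eigenvalues and the positive eigenvalue $w_+-q$, with eigenvector $(0,1,w_+)$.

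Hence there are a ball $U$ about the origin and a cone $\mathcal K\subset\{2C_0|m_1|\le m_2\}$ about this eigenvector with the following property. While an orbit stays in $U$, a nonzero vector $m$ which starts in $\mathcal K$ remains there, and $m_2$ grows at a fixed exponential rate. We take $U$ so small that $X+u<\rho$ in $U$. Then, off the $z$-axis,
$$(e^{\lambda t}xx')'=e^{\lambda t}\big(x'^2+(\rho-X-u)x^2\big)>0\quad\text{in }U. \tag{12}$$
Choose $d>0$ so small that $\gamma^+$ stays in $U$ until it meets the plane $x=d$, and that the inequalities of Lemma 5 hold at this point.

Next we choose a section. On the tail of the loop, $x$ and $x'$ decay at the rate $|w_-|>q$, while $u'\ge-qu$. So $|x|+|x'|=o(u)$. Take a point $p^*$ far out on this tail, and let $\Sigma$ be the plane $u=u(p^*)$. We give the coordinates $(a,c)$ to the point obtained by adding $a(1,w_+,0)$ to the point of $\Sigma$ on the local stable manifold with $x=c$. Consider the rectangle
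$$|a|\le a_0,\qquad |c|\le c_0:=2x(p^*).$$
If $p^*$ is near enough to the origin and $a_0$ is small, then $u'<0$ on the rectangle. Moreover the variation $\partial/\partial a$ has
$$m=(w_+x'-x'',\,-u',\,-w_+u')\in\mathcal K .$$

An orbit starting in the rectangle with $a>0$ remains in $U$ until it meets $x=d$ near $\gamma^+$. It then follows $\gamma^+$ and returns to $\Sigma$ near $p^*$. This defines a return map $\Pi=(A,C)$ with $|C|<c_0$. By symmetry, $\Pi(-a,-c)=-\Pi(a,c)$. As $a\to0^+$, the time spent in $U$ tends to infinity, and $\Pi(a,c)$ tends to the point $p(R)$ where $\gamma^+$ returns to $\Sigma$. Both limits are uniform in $c$ and $R$.

Carry $\partial/\partial a$ to the plane $x=d$, and add a multiple of the vector field to make $\delta x=0$. Then $m_1=x'\delta x'$ and $m_2=x'\delta u$. Therefore
$$2C_0|\delta x'|\le\delta u,\qquad\text{and}\qquad \delta u\to\infty\ \text{ uniformly as }a\to0^+ .$$
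At $R=R^*$, and at the point of $\gamma^+$ in this plane, the differential of $A$ is a fixed positive multiple of $\psi\,\delta x'+\chi\,\delta u$. By Lemma 5 this is at least $\chi\,\delta u/2$. By continuity, after decreasing $a_0$ we have
$$\partial A/\partial a\ge3\qquad\text{for }0<a\le a_0,\ \ |c|\le c_0,\ \ R\text{ near }R^*. \tag{13}$$

Now let $R>R^*$, and let $-\ell$ be the $a$-coordinate of $p(R)$. We claim that $\ell>0$. At $p(R)$ we have $x>0>x'$. If $\ell=0$, then $\gamma^+$ tends to the origin within $U$, and by (12) $x$ never vanishes. If $\ell<0$, then $\gamma^+$ reaches $x=d$ again, and by (12) $x'$ changes sign a second time before $x$ has a zero. Both cases contradict Theorem 1(c). Since $\ell\to0$ as $R\to R^*$, we may choose $R^{**}$ so that $0<\ell\le a_0$.

Let $a_2=2\ell/3$. By (13), $A(a_2,c)\ge\ell>a_2$. Choose $a_1\in(0,a_2)$ so small that $A(a_1,c)<-a_2$ for $|c|\le c_0$. Then $\Pi$ stretches each of the two rectangles
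$$S_\pm=\{a_1\le\pm a\le a_2,\ |c|\le c_0\}$$
across both of them.

Given signs $\epsilon_i$, $i\in\mathbb Z/n\mathbb Z$, consider on $\prod S_{\epsilon_i}$ the $2n$ functions
$$A(a^i,c^i)-a^{i+1},\qquad c^i-C(a^{i-1},c^{i-1}).$$
The first has opposite signs on the two faces where $a^i$ is extreme, and the second on the two faces where $c^i$ is extreme. By the Poincaré–Miranda theorem they have a common zero. This is a periodic orbit with the given itinerary. (Covering arguments of this kind are standard; see [5].) Every other itinerary is obtained by taking limits in the compact set $S_+\cup S_-$. The return times on this set are bounded, so the flow has positive entropy. This proves (a).

For (b) we count sign changes. Each excursion from $|x|=d$ to $\Sigma$ is close to an arc of $\gamma^\pm$, so on it $x\ne0$ and $x'$ changes sign once. In the following passage through $U$, (12) shows that $xx'$ vanishes exactly once. If the next excursion has the same sign, this zero is a sign change of $x'$. Otherwise it is a zero of $x$. So a block of $n$ equal symbols gives $2n-1$ sign changes of $x'$ between consecutive zeros of $x$. It remains to take alternating blocks of lengths $(M_j+1)/2$. ∎

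Taking $M_j\in\{1,3\}$ gives the conclusion of Theorem 2 of [8], without Conditions A and B.

## 4. Convergence of solutions when $3s\le2q+1$

Chen [3] used Liapunov functions to exclude homoclinic orbits in this range. The first step in the main case below, that $x$ has no zeros, is an argument of that kind. We have not been able to check how much of the next theorem his paper contains. The criteria for convergence collected in [11] are $2s\le q$ and $R<R_0$.

**Theorem 3.** *If $3s\le2q+1$, then for every $R>0$ every solution of (1) converges to an equilibrium.*

*Proof.* The cases $R\le1$ and $\beta\le0$ are classical. For $R\le1$, the function $x^2/s+y^2+z^2$ is a Liapunov function. Next, $H=x'^2/2-\rho X+X^2/2+uX$ satisfies $H'=-\lambda x'^2+u'X$. If $\beta<0$, then $H-qu^2/(2\beta)$ has derivative $-\lambda x'^2+u'^2/\beta\le0$. If $\beta=0$, then $u$ decays exponentially and $\int^\infty x'^2<\infty$. Convergence follows in each case.

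So let $R>1$, $\beta>0$ and $\kappa\le0$. Since $s<q+1$, the two nonzero equilibria are asymptotically stable. Every $\omega$-limit set consists of solutions which are bounded on the whole line. It therefore suffices to show that each nonzero solution of this kind has a nonzero equilibrium in its $\omega$-limit set.

Fix such a solution. For bounded $f$, let $L_af(t)=a\int_0^\infty e^{-a\tau}f(t-\tau)\,d\tau$. Define the positive functions
$$v=L_qX=qu/\beta,\qquad k_0=L_\lambda(Xv),\qquad k_1=L_\lambda(X^2).$$
The polynomial
$$K=-XB=X(\rho-X/2-u)-(x'^2+\lambda xx')/2$$
satisfies $K'+\lambda K=\beta Xv+|\kappa|X^2$, by (4). Hence $\lambda K=\beta k_0+|\kappa|k_1>0$. It follows that $x$ never vanishes, that $B<0$, and that $w_-<w<w_+$. Since $e^{\lambda t}K$ is increasing, the last paragraph of the proof of Lemma 1 shows that the solution does not tend to the origin.

Because $w'=K/X-X/2$ and $\beta+|\kappa|=\lambda/2$,
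$$\lambda w'=\beta\,(k_0/X-X)+|\kappa|\,(k_1/X-X). \tag{14}$$
Put $\zeta=X/v$, $g=k_0/(Xv)$ and $G=v\ln(k_0/v^2)+(2+\lambda/q)v$. Direct calculation gives
$$\lambda(k_0/X-X)+G'=vF,\qquad F=q(\zeta-1)\ln(\zeta g)+\lambda(1-g)^2/g,$$
$$k_1/X-X+\frac2\lambda\big(\sqrt{k_1}\big)'=\frac{(X-\sqrt{k_1})^2(X+\sqrt{k_1})}{X\sqrt{k_1}}\ge0 .$$

We claim that $F\ge0$, with equality only at $\zeta=g=1$. The first term of $F$ is negative only if $\zeta=1-\theta+\theta/g$ for some $\theta\in(0,1)$. In that case $\zeta\ge\theta/g$, and the inequality $|\ln(a/b)|\le|a-b|/\sqrt{ab}$ gives
$$|(\zeta-1)\ln(\zeta g)|\le\sqrt\theta\,(1-\theta)\,\frac{(1-g)^2}{g}\le\frac25\,\frac{(1-g)^2}{g}.$$
Since $q<2s<2\lambda$, the claim follows.

By (14),
$$\big(\lambda^2w+\beta G+2|\kappa|\sqrt{k_1}\big)'\ge\beta vF .$$
The function being differentiated is bounded above, so $\int_0^\infty vF<\infty$. Choose $t_n\to\infty$ along which the solution converges to a point other than the origin. The corresponding translates converge to a nonzero bounded solution on which $F\equiv0$. There $X=v$, so $v'=0$, and this solution is a nonzero equilibrium. ∎

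We close with what remains open. One expects that when $3s>2q+1$, the number $R^*$ is the exact boundary of global convergence. One half of this follows from Theorem 1(c): *for every $R>R^*$, some solution fails to converge.*

Indeed, suppose that all solutions converge. If the nonzero equilibria are not asymptotically stable, then the stable sets of all three equilibria have measure zero, which is impossible. (At the Hopf value, an orbit on the center manifold which spiralled into the equilibrium would make it asymptotically stable.) If they are asymptotically stable, split the half-space $x>0$ into two nonempty sets. The first consists of the points whose orbits stay in $x>0$ and tend to the equilibrium there, and it is open. The second consists of the points whose orbits reach $x=0$ or tend to the origin. It is also open, because both $\gamma^+$ and $\gamma^-$ enter $x<0$. This contradicts connectedness.

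We have not proved the other half, that every solution converges for $R<R^*$. Theorem 1(a) controls only the unstable manifold of the origin. For $(s,q)=(10,8/3)$, convergence is known for $R\le12$ by a computer-assisted argument of Parker [17]. It would also be of interest to make $R^{**}$ explicit.
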